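\documentclass{amsart}

\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}
\usepackage[nameinlink,capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\StMod}{StMod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
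\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\CF}{CF}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title[Fusion systems from spectral representations]{Recovering the fusion system of a block \\ via equivariant homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that blocks of finite groups which are stably equivalent of Morita type over the sphere spectrum have isomorphic defect groups and fusion systems, and that Morita equivalent blocks over the sphere are isotypic. As an application, the module category of the spherical group ring $\bS[G]$ determines the $p$-completed classifying space of $G$ at every prime.
\end{abstract}

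\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a finite group and $p$ a prime. This paper asks how much of the $p$-local structure of $G$ can be read off from its representations. We work in spectral representation theory, that is, with the category
\[
\Rep(G,R)=\Ind\Fun(BG,\Perf(R))
\]
and its stable module category $\StMod(G,R)$ for a commutative ring spectrum $R$, as in \cite{Bar22}. If $R$ is a regular ring, the localizing tensor ideals of $\Rep(G,R)$ are parametrized by the spectrum of $H^*(G;R)$ \cite{Bar22}. For a field of characteristic $p$, this space is glued from the elementary abelian $p$-subgroups of $G$. In the corresponding classification over a Lubin--Tate theory, abelian $p$-subgroups of bounded rank take their place \cite{BCHNP}. Here we pass to the initial coefficient ring, the sphere. We show that all $p$-subgroups and their fusion then become visible, and that the tensor product is not needed to see them.

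Without the tensor product, the natural object of study is a block. Let $k$ be a finite field of characteristic $p$, with ring of Witt vectors $\cO$, and let $\bS_k$ be the finite \'etale extension of the $p$-complete sphere with $\pi_0\bS_k=\cO$. Each block $b$ of $kG$ determines a factor $\bS_k[G]b$ of the group ring. The $p$-local structure of $b$ consists of a defect group $D$ and a fusion system $\cF_b$ on $D$. For the principal block, these are a Sylow $p$-subgroup and the conjugation maps between its subgroups. A basic problem of block theory is whether $(D,\cF_b)$ is an invariant of the module category of the block, or even of its derived or stable category. Our main theorem solves this problem over the sphere.

\begin{thmx}[\cref{thm:fusion}]\label{thma}
Let $b$ and $c$ be blocks of finite groups $G$ and $H$. If $\bS_k[G]b$ and $\bS_k[H]c$ are stably equivalent of Morita type, then there is an isomorphism between the defect groups of $b$ and $c$ which identifies their fusion systems.
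\end{thmx}

The hypothesis is spelled out in \cref{def:equivalence}. It holds in particular whenever the two $\infty$-categories of modules are $\bS_k$-linearly equivalent. In that case we call the blocks \emph{Morita equivalent}; this is the spectral form of a derived equivalence.

\subsection{Context and consequences of the main theorem}

The analogue of \cref{thma} over $k$ is false, because there are non-isomorphic $2$-groups with isomorphic modular group algebras \cite{GMR22}. Over $\cO$ the problem is, to our knowledge, open in general. It was settled for group rings of $p$-groups by Roggenkamp and Scott \cite{RS87}, and for nilpotent blocks by Puig \cite{Pui99}. For arbitrary blocks, local structure is known to be preserved by equivalences that are assumed to interact well with $p$-subgroups. These include Puig's basic equivalences \cite{Pui99}, Rickard's splendid equivalences \cite{Ric96}, and the $p$-permutation equivalences studied by Boltje and Perepelitsky \cite{BP}. \Cref{thma} makes no assumption of this kind.

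Equivalences between blocks over ring spectra were proposed by Treumann \cite{Tre15}. Feng, Treumann, and Yuan \cite{FTY} formulated Brou\'e's abelian defect group conjecture with such coefficients. They proved it for cyclic defect groups and showed that it implies the derived equivalence predicted by Brou\'e. Brou\'e \cite{Bro90} also predicted an \emph{isotypy}, a compatible family of character correspondences between the blocks of all centralizers. A derived equivalence over $\cO$ is not known to provide one. An equivalence over the sphere does.

\begin{thmx}[\cref{thm:isotypy}]\label{thmb}
Suppose $k$ is a splitting field for the subgroups of $G$ and $H$. If $\bS_k[G]b$ and $\bS_k[H]c$ are Morita equivalent, then $b$ and $c$ are isotypic. In particular, Brou\'e's conjecture over the sphere implies Brou\'e's isotypy conjecture.
\end{thmx}

For whole groups we obtain the following. By comparison, the integral group ring $\mathbb{Z}G$ does not determine $G$ \cite{Her01}, and we are not aware of a proof that it determines the Sylow subgroups.

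\begin{thmx}[\cref{cor:groups}]\label{thmc}
If the $\infty$-categories of modules over $\bS[G]$ and $\bS[H]$ are equivalent, then for every prime $p$ the groups $G$ and $H$ have isomorphic Sylow $p$-subgroups and $p$-fusion systems, and $BG_p^\wedge\simeq BH_p^\wedge$.
\end{thmx}

Treumann asked whether derived equivalent blocks remain equivalent over $p$-adic $K$-theory \cite[\S1]{Tre15}. Over the sphere the answer is negative.

\begin{thmx}[\cref{prop:example}]\label{thmd}
There are two $2$-blocks which are Morita equivalent over $\cO$ but not over $\bS_k$.
\end{thmx}

Consequently, \cref{thma} does not settle the classical problem over $\cO$.

\subsection{Strategy of proof}

The classical route to local structure is the Brauer construction on complexes of permutation modules. A bimodule $X$ that induces an equivalence over the sphere is only a finite spectrum with a homotopy coherent action, and we do not know that it is built from permutation modules. We therefore apply a Brauer construction to Hochschild homology instead.

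The Hochschild homology of $\bS_k[G]$ is the suspension spectrum of the free loop space of $BG$. For a finite $p$-group $Q$, consider the stable maps from $BQ$ to this spectrum, modulo transfers from proper subgroups of $Q$. By the Segal conjecture, they form the module
\[
V_Q(G)=\bigoplus_{[\varphi\colon Q\to G]}\HH_0(\cO C_G(\varphi)).
\]
A bimodule induces maps between these modules, naturally in $Q$. The main point is to show that the maps respect the displayed decomposition and its refinement by blocks. For this we use the maps from $BQ$ to the Hochschild \emph{cohomology}. They act on $V_Q(G)$, and rationally they account for the centre of every $\cO C_G(\varphi)$. The summands are therefore intrinsic, and they are indexed by Brauer pairs. Restriction in $Q$ then recovers the inclusions between Brauer pairs, hence the fusion system.

To obtain an isotypy, we express these maps through characters of $X$. Their compatibility with decomposition maps is a Lefschetz formula (\cref{thm:lefschetz}), which we deduce from the cyclotomic Frobenius.

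\subsection{Comments on the methodology}

The use of the Segal conjecture to recover Sylow subgroups from the stable homotopy type of $BG$ goes back to Nishida \cite{Nis85}. Martino and Priddy showed that the stable homotopy type records a linearization of the functor $Q\mapsto\Hom(Q,G)/G$, while the functor itself encodes fusion \cite{MP95,MP96}. What is new here is that the action of Hochschild cohomology undoes this linearization in a Morita invariant way.

Several algebraic ingredients have precedents. The homomorphisms $\beta_\varphi$ of \cref{prop:centre} are versions of the ghost maps of the crossed Burnside ring, see \cite{Bou03}. The passage from an orthogonal bimodule character to local perfect isometries is modelled on \cite{Bro90,BP}. Those arguments rely on the integrality of character multiplicities, which is not available to us; the action of the centre replaces it. We do not prove that an equivalence over the sphere gives rise to a splendid Rickard equivalence.

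\subsection{Outline of the document}

\Cref{sec:prelim} collects background material. The remaining sections fit together as follows.
\[
\begin{tikzcd}[column sep=small]
\text{Segal conjecture} \ar[r] & \text{Brauer quotients (\S\ref{sec:segal})} \ar[r] \ar[d] & \text{fusion systems (\S\ref{sec:fusion})} \ar[d] \\
\text{cyclotomic Frobenius} \ar[r] & \text{Lefschetz formula (\S\ref{ssec:lefschetz})} \ar[r] & \text{isotypies (\S\ref{ssec:isotypy})}
\end{tikzcd}
\]

\subsection{Conventions and terminology}

From now on $R=\bS_k$ and $K=\cO[1/p]$. As a spectrum, $R$ is a finite sum of $p$-complete spheres. Algebras are $\mathbb{E}_1$-$R$-algebras, modules are right modules, and tensor products of $R$-modules are formed over $R$. For a space $T$ we put $R[T]=R\otimes_{\bS}\Sigma^\infty_+T$, and we write $\rep(G,R)=\Fun(BG,\Perf(R))$.

All groups are finite unless stated otherwise, and $P$ and $Q$ denote $p$-groups. We identify the block idempotents of $\cO G$ with those of $kG$. Given $\varphi\colon Q\to G$, we write $C_G(\varphi)$ for the centralizer of its image, and $C_G(\varphi,g)$ for the subgroup which also centralizes $g$.

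\section{Preliminaries on blocks and Hochschild homology}\label{sec:prelim}

In this section we encode the fusion system of a block in a functor on $p$-groups, define the equivalences under consideration, and list the properties of Hochschild homology that we need.

\subsection{Recollections on Brauer pairs}

For a $p$-subgroup $P\le G$, the Brauer homomorphism $\Br_P\colon(kG)^P\to kC_G(P)$ discards the coefficients outside $C_G(P)$. A \emph{Brauer pair} $(P,e)$ consists of a $p$-subgroup $P$ and a block $e$ of $kC_G(P)$. Brauer pairs form a $G$-poset with the following properties, due to Alperin and Brou\'e; see \cite[Part IV]{AKO11}.
\begin{enumerate}
\item Given $(P',e')$ and $P\le P'$, there is a unique $e$ with $(P,e)\le(P',e')$. If $P$ is normal in $P'$, it is the unique $P'$-stable block with $\Br_{P'}(e)e'=e'$.
\item The pair $(P,e)$ \emph{belongs to} a block $b$ of $kG$ if $(1,b)\le(P,e)$, or equivalently if $\Br_P(b)e=e$. The maximal pairs belonging to $b$ are all conjugate.
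\end{enumerate}
Fix a maximal pair $(D,e_D)$ belonging to $b$, and let $(P,e_P)\le(D,e_D)$ for $P\le D$. Then $D$ is a defect group of $b$. The morphisms $P\to D$ in the fusion system $\cF_b$ are the conjugations by elements $g\in G$ with ${}^g(P,e_P)\le(D,e_D)$.

\begin{definition}
A \emph{$Q$-point} of $b$ is a $G$-conjugacy class of pairs $(\varphi,e)$, where $\varphi\colon Q\to G$ is a homomorphism and $(\varphi(Q),e)$ is a Brauer pair belonging to $b$. We write $\cP_b(Q)$ for the set of $Q$-points. There is exactly one point with $\varphi=1$, which we call \emph{trivial}.

For $\alpha\colon Q'\to Q$ put $\alpha^*(\varphi,e)=(\varphi\alpha,e')$, where $(\varphi\alpha(Q'),e')\le(\varphi(Q),e)$. This makes $\cP_b$ a contravariant functor on finite $p$-groups. We denote by $\iota_b\in\cP_b(D)$ the class of $(D\hookrightarrow G,e_D)$.
\end{definition}

\begin{lemma}\label{lem:yoneda}
Let $b$ and $c$ be blocks with maximal Brauer pairs $(D,e_D)$ and $(E,f_E)$. For every natural isomorphism $\eta\colon\cP_b\to\cP_c$ there is an isomorphism $\kappa\colon D\to E$ such that $\eta(\iota_b)=\kappa^*\iota_c$, and $\kappa$ identifies $\cF_b$ with $\cF_c$.
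\end{lemma}
\begin{proof}
Since maximal pairs are conjugate, every point of $c$ is pulled back from $\iota_c$. Thus $\eta(\iota_b)=\kappa^*\iota_c$ for some $\kappa\colon D\to E$. Then $\iota_b=\kappa^*\eta^{-1}(\iota_c)$, so the inclusion $D\hookrightarrow G$ factors through $\kappa$, and $\kappa$ is injective. By symmetry $|D|=|E|$, so $\kappa$ is an isomorphism.

For $P\le D$, a homomorphism $\theta\colon P\to D$ lies in $\cF_b$ if and only if $\theta^*\iota_b=\iota_b|_P$. Applying $\eta$ turns this condition into $(\kappa\theta)^*\iota_c=(\kappa|_P)^*\iota_c$, which says that $\kappa\theta\kappa^{-1}$ lies in $\cF_c$.
\end{proof}

\subsection{Blocks over the sphere}

Block idempotents are central in $\pi_*R[G]=\pi_*R\otimes_{\cO}\cO G$. Hence there are no nonzero maps, in any degree, between the summands of the free module cut out by distinct blocks. This gives a decomposition $R[G]\simeq\prod_bR[G]b$, and the categories $\Mod(R[G]b)$ are the indecomposable factors of $\Mod(R[G])$.

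We regard an $(R[G],R[H])$-bimodule $X$ as a representation of $G\times H$ via $(g,h)x=gxh^{-1}$. Suppose that $X$ is perfect on each side. Since $R[H]$ is self-dual as a bimodule, we have
\[
X^\vee:=\Hom_R(X,R)\simeq\Hom_{R[H]}(X,R[H]),
\]
and likewise for $G$. So $X^\vee$ is perfect on each side, and $-\otimes_{R[H]}X^\vee$ is right adjoint to $-\otimes_{R[G]}X$.

\begin{definition}\label{def:equivalence}
Let $A=R[G]b$ and $B=R[H]c$. An $(A,B)$-bimodule $X$, perfect on each side, is a \emph{stable equivalence of Morita type} if the cofibres of the unit and counit
\[
A\longrightarrow X\otimes_BX^\vee,\qquad X^\vee\otimes_AX\longrightarrow B
\]
are perfect as bimodules. It is a \emph{Morita equivalence} if both cofibres vanish.
\end{definition}

\begin{remark}
Every $R$-linear equivalence $\Mod(A)\simeq\Mod(B)$ is given by a Morita equivalence. A Morita equivalence identifies the factors of $\Rep(G,R)$ and $\Rep(H,R)$ belonging to $b$ and $c$. A stable equivalence of Morita type does the same for the quotients $\StMod(G,R)$ and $\StMod(H,R)$ by the localizing subcategories generated by the group rings.
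\end{remark}

\subsection{Recollections on Hochschild homology}

For an algebra $A$, put $A^e=A\otimes A^{\mathrm{op}}$, and let
\[
\HH(A)=A\otimes_{A^e}A,\qquad Z(A)=\End_{A^e}(A).
\]
The centre $Z(A)$ acts on $\HH(A)$. It also acts naturally on every bimodule $X$ on which $A$ acts from one side; we write $z_X$ for the action of $z$. We use the following standard facts, for which we refer to \cite{HSS17,CCRY}.

\begin{enumerate}
\item[(H1)] Hochschild homology is a symmetric monoidal functor on small $R$-linear stable $\infty$-categories, with $\HH(\Perf(A))=\HH(A)$. It takes cofibre sequences of functors to sums of maps. In particular, an $(A,B)$-bimodule $X$ which is perfect over $B$ induces a map $\HH(X)\colon\HH(A)\to\HH(B)$, and this construction is additive and takes tensor products of bimodules to composites.

\item[(H2)] For an $R[G]$-bimodule $M$ we have $R[G]\otimes_{R[G]^e}M\simeq M_{hG}$, where $G$ acts by conjugation. Writing $G^{\mathrm{ad}}$ for $G$ with this action and $LBG$ for the free loop space, we obtain
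\[
\HH(R[G])\simeq R[G^{\mathrm{ad}}]_{hG}\simeq R[LBG].
\]
Evaluation at $1$ gives $Z(R[G])\simeq R[G^{\mathrm{ad}}]^{hG}$. The projection onto the bimodule $R[G]b$ is an idempotent $\tilde b\in\pi_0Z(R[G])$, which cuts out the summand $\HH(R[G]b)$.

\item[(H3)] For $Y\in\rep(\Gamma,R)$, the functor $-\otimes_{R[\Gamma]}Y$ induces a map $t_Y\colon R[LB\Gamma]\to R$. A homomorphism $\varphi\colon Q\to\Gamma$ and an element $g\in C_\Gamma(\varphi)$ define a map $BQ\to LB\Gamma$. The pullback of $t_Y$ along it is the element of $\pi_0R^{hQ}$ given by the trace of $g$ on the dualizable object $\varphi^*Y\in\rep(Q,R)$.
\end{enumerate}

\section{Brauer quotients via the Segal conjecture}\label{sec:segal}

We now introduce a Brauer construction for spectra with a group action. Applied to Hochschild homology, it produces the blocks of all centralizers of $p$-subgroups. Applied to traces, it produces local characters of spectral representations.

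\subsection{Brauer quotients of spectra}

\begin{definition}
For an $R$-module $E$ with an action of $Q$, put
\[
\Phi(Q,E)=\pi_0E^{hQ}\Big/\sum_{P<Q}\tr_P^Q\pi_0E^{hP},
\]
where the sum runs over the proper subgroups and $\tr_P^Q$ is the transfer.
\end{definition}

This is an $\cO$-linear functor of $E$. The projection formula gives natural products $\Phi(Q,E)\otimes\Phi(Q,E')\to\Phi(Q,E\otimes E')$. A surjection $\alpha\colon Q'\to Q$ pulls transfers from proper subgroups back to transfers from proper subgroups, so it induces an \emph{inflation} map $\alpha^*\colon\Phi(Q,E)\to\Phi(Q',\alpha^*E)$.

The following is the Segal conjecture, proved by Carlsson \cite{Car84}, together with its extension by Lewis, May, and McClure \cite{LMM82}. We use that for $p$-groups, completion at the augmentation ideal of the Burnside ring is subsumed by $p$-completion.

\begin{theorem}\label{thm:segal}
Let $Q$ be a finite $p$-group.
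\begin{enumerate}
\item For a finite $Q$-set $S$, the $\cO$-module $\pi_0R[S]^{hQ}$ is free on the elements $\tr_P^Q(s)$, indexed by the $Q$-conjugacy classes of pairs with $P\le Q$ and $s\in S^P$.
\item For a finite groupoid $T$ with trivial action, $\pi_0R[T]^{hQ}$ is free on the elements $\tr_P^Q(x)$, indexed by the $Q$-conjugacy classes of pairs with $P\le Q$ and $x\in[BP,T]$.
\end{enumerate}
In particular, $\Phi(Q,R[S])$ is free on $S^Q$, and $\Phi(Q,R[T])$ is free on $[BQ,T]$.
\end{theorem}

Thus $\pi_0R^{hQ}$ is the Burnside ring of $Q$ tensored with $\cO$. The \emph{mark} of $\xi\in\pi_0R^{hQ}$ at a subgroup $P$ is the class of its restriction in $\Phi(P,R)=\cO$. The mark of a finite $Q$-set $S$ is $|S^P|$.

\subsection{The action of the centre}

Let $Q$ act trivially on $\HH(R[G])$ and $Z(R[G])$, and put
\[
V_Q(G)=\Phi(Q,\HH(R[G])),\qquad Z_Q(G)=\pi_0Z(R[G])^{hQ}.
\]
By \cref{thm:segal}, $V_Q(G)$ is free on the conjugacy classes $[\varphi,g]$ of pairs with $\varphi\colon Q\to G$ and $g\in C_G(\varphi)$. Hence
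\begin{equation}\label{eq:V}
V_Q(G)=\bigoplus_{[\varphi]}\HH_0(\cO C_G(\varphi)),
\end{equation}
where $\HH_0$ denotes the quotient by commutators.

An element $z\in Z_Q(G)$ is an endomorphism of $R[G]$ as a representation of $Q\times G\times G$, with $Q$ acting trivially. It therefore acts on $V_Q(G)$. Let $R[G]_\varphi$ and $z_\varphi$ be the restrictions of $R[G]$ and $z$ along $q\mapsto(q,\varphi(q),\varphi(q))$. Then $\Phi(Q,R[G]_\varphi)=\cO C_G(\varphi)$. We regard $\tilde b$ as an element of $Z_Q(G)$ by inflation.

\begin{proposition}\label{prop:centre}
Let $\varphi\colon Q\to G$ be a homomorphism.
\begin{enumerate}
\item The map $\Phi(Q,z_\varphi)$ is multiplication by an element $\beta_\varphi(z)\in Z(\cO C_G(\varphi))$. The action of $z$ on the $\varphi$-summand of \eqref{eq:V} is multiplication by $\beta_\varphi(z)$.
\item For each $g\in C_G(\varphi)$ there is an element $z_{\varphi,g}\in Z_Q(G)$ such that, for all $\psi\colon Q\to G$,
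\[
\beta_\psi(z_{\varphi,g})=\sum_{y\in G,\ {}^y\varphi=\psi}ygy^{-1}.
\]
\item For a block $b$, the element $\beta_\varphi(\tilde b)$ is the idempotent lifting $\Br_{\varphi(Q)}(b)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The subgroup $C_G(\varphi)\times C_G(\varphi)$ of $Q\times G\times G$ centralizes the image of $Q$. So $\Phi(Q,z_\varphi)$ is a map of $\cO C_G(\varphi)$-bimodules, that is, multiplication by a central element.

For a representation $M$ of $Q\times G$, the canonical map $M\to M_{hG}$ is $(Q\times G)$-equivariant and natural in $M$. Take $M=R[G^{\mathrm{ad}}]$ and restrict to the graph $L_\varphi\le Q\times G$ of $\varphi$. We obtain a $Q$-equivariant map $R[G]_\varphi\to\HH(R[G])$ which intertwines $z_\varphi$ with the action of $z$. On Brauer quotients it sends $g$ to $[\varphi,g]$. This proves the second claim.

(2) By (H2) we have $Z_Q(G)=\pi_0R[G^{\mathrm{ad}}]^{h(Q\times G)}$. In this description, $\beta_\psi$ is restriction to $L_\psi$ followed by passage to the Brauer quotient. The element $g$ is fixed by $L_\varphi$, and we set $z_{\varphi,g}=\tr_{L_\varphi}^{Q\times G}(g)$. Apply the double coset formula to its restriction to $L_\psi$. Modulo transfers from proper subgroups, only the cosets $(1,y)L_\varphi$ fixed by $L_\psi$ contribute. These are the cosets with ${}^y\varphi=\psi$, and each contributes $ygy^{-1}$.

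(3) The map $\beta_\varphi$ is a ring homomorphism, so $\beta_\varphi(\tilde b)$ is idempotent. For any $E$, the map $E^{hQ}\to E$ induces a natural map from $\Phi(Q,E)$ to the classical Brauer quotient of the $\cO Q$-module $\pi_0E$. For $E=R[G]_\varphi$ this is the reduction $\cO C_G(\varphi)\to kC_G(\varphi)$. Since $\tilde b$ acts on $\pi_0R[G]$ by $b$, the claim follows.
\end{proof}

Write $V_Q(b)=\Phi(Q,\HH(R[G]b))=\tilde bV_Q(G)$. For a point $x=(\varphi,e)$, put
\[
V_x=\HH_0(\cO C_G(\varphi)e),\qquad Z_x=Z(\cO C_G(\varphi)e).
\]

\begin{corollary}\label{cor:order}
We have $V_Q(b)=\bigoplus_{x\in\cP_b(Q)}V_x$. The $K$-span of the image of $Z_Q(G)$ in $\End_K(K\otimes V_Q(b))$ is $\prod_xK\otimes Z_x$. An element of this span preserves the lattice $V_Q(b)$ if and only if it lies in $\prod_xZ_x$.
\end{corollary}
\begin{proof}
The decomposition follows from parts (1) and (3) of \cref{prop:centre}. The elements in part (2) yield nonzero multiples of all class sums of $C_G(\varphi)$, and they vanish on the other summands. This gives the second claim.

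For a group $C$, let $\epsilon$ be the linear form on its group algebra that extracts the coefficient of $1$. The pairing $(z,y)\mapsto\epsilon(zy)$ identifies $\HH_0(\cO C)$ with the $\cO$-dual of $Z(\cO C)$, as a module over $Z(\cO C)$. So $z\in Z(KC)$ preserves $\HH_0(\cO C)$ if and only if it preserves $Z(\cO C)$, that is, if and only if $z\in Z(\cO C)$.
\end{proof}

We single out one central element, which will allow us to discard perfect bimodules. Let $\zeta=|G|-\tr_1^G(1)\in\pi_0R[G^{\mathrm{ad}}]^{hG}=\pi_0Z(R[G])$. Its inflation to $Z_Q(G)$ is $|G|-z_{1,1}$.

\begin{lemma}\label{lem:zeta}
The element $\zeta$ acts by $|G|$ on every summand of \eqref{eq:V} with $\varphi\ne1$. It acts nilpotently, from the left, on every perfect $R[G]$-bimodule.
\end{lemma}
\begin{proof}
The first claim follows from \cref{prop:centre}(2). The image of $\zeta$ in $\pi_0R[G]$ is zero, so $\zeta$ acts by zero on the free bimodule of rank one. The bimodules on which it acts nilpotently form a thick subcategory.
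\end{proof}

\subsection{Local characters}

\begin{definition}
Let $Y\in\rep(\Gamma,R)$, let $\varphi\colon Q\to\Gamma$, and let $g\in C_\Gamma(\varphi)$. The \emph{local character} $\chi_Y(\varphi,g)\in\cO$ is the mark at $Q$ of the trace of $g$ on $\varphi^*Y$.
\end{definition}

Marks are compatible with inflation, so this depends on $\varphi$ only through its image. For a subgroup $Q\le\Gamma$ we also write $\chi_Y(Q,g)$. The function $\chi_Y(1,-)$ is the ordinary character of the complex $Y\otimes\cO$. Traces are invariant under transposition, so
\begin{equation}\label{eq:dual}
\chi_{Y^\vee}(\varphi,g)=\chi_Y(\varphi,g^{-1}).
\end{equation}
For a finite $\Gamma$-set $S$, the trace of $g$ on $\varphi^*R[S]$ is the class of the $Q$-set $S^g$. Hence $\chi_{R[S]}(\varphi,g)$ counts the points fixed by both $\varphi(Q)$ and $g$.

Let $X$ be an $(R[G],R[H])$-bimodule which is perfect on each side. Define a bilinear map $\mu_X\colon V_Q(G)\times V_Q(H)\to\cO$ by
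\[
\mu_X([\varphi,g],[\psi,h])=\chi_X((\varphi,\psi),(g,h^{-1})).
\]
For the diagonal bimodule $R[G]$ we denote this form by $(-,-)$. The summands of \eqref{eq:V} are orthogonal for it. On the summand with $C=C_G(\varphi)$, the orthogonality relations give
\begin{equation}\label{eq:form}
(g,h)=\#\{x\in C\mid gxh=x\}=\sum_{\chi\in\Irr(C)}\chi(g)\chi(h),
\end{equation}
where $\Irr(C)$ is the set of irreducible characters over an algebraic closure $\bar K$. So the form is symmetric and nondegenerate over $K$, and central elements are self-adjoint.

Let $I_X\colon V_Q(G)\to V_Q(H)$ be the map induced by $\HH(X)$.

\begin{proposition}\label{prop:matrix}
Let $y\in V_Q(G)$ and $y'\in V_Q(H)$.
\begin{enumerate}
\item We have $(I_Xy,y')=\mu_X(y,y')=(y,I_{X^\vee}y')$. In particular,
\begin{equation}\label{eq:matrix}
I_X[\varphi,g]=\sum_{[\psi,h]}\frac{\chi_X((\varphi,\psi),(g,h))}{|C_H(\psi,h)|}\,[\psi,h].
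\end{equation}
\item For $z\in Z_Q(G)$ and $z'\in Z_Q(H)$, the value $\mu_X(zy,z'y')$ depends on $z$ and $z'$ only through the composite $z_Xz'_X\in\pi_0\End_{G\times H}(X)^{hQ}$. It vanishes if this composite does.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the functor $\Perf(R[G\times H])\to\Perf(R)$ attached to the representation $X$ as in (H3). It factors as $(-\otimes_{R[G]}X)\otimes\mathrm{id}$ followed by the functor attached to the representation $R[H]$ of $H\times H$. By (H1),
\[
t_X\simeq t_{R[H]}\circ(\HH(X)\otimes\mathrm{id})\colon R[LBG]\otimes R[LBH]\longrightarrow R.
\]
Apply $\Phi(Q,-)$ and evaluate on the product of $[\varphi,g]$ and $[\psi,h^{-1}]$. By (H3), this gives $\mu_X(y,y')=(I_Xy,y')$. Formula \eqref{eq:matrix} follows from \eqref{eq:form}. By \eqref{eq:dual} we have $\mu_{X^\vee}(y',y)=\mu_X(y,y')$, which gives the other equality.

(2) We may take $y=[\varphi,g]$ and $y'=[\psi,h]$. Let $Q$ act on $X$ through $(\varphi,\psi)$. The two module structures and the trace give $Q$-equivariant maps
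\[
R[G]_\varphi\otimes R[H]_\psi\longrightarrow\End_R(X)\longrightarrow R.
\]
On Brauer quotients, the composite induces $\mu_X$ on $\cO C_G(\varphi)\times\cO C_H(\psi)$. The first map sends $z_\varphi(g)\otimes z'_\psi(h)$ to the composite of $z_Xz'_X$ with the automorphism $x\mapsto gxh$. By \cref{prop:centre}(1), $\mu_X(zy,z'y')$ is the mark of the trace of this endomorphism, which proves the claim.
\end{proof}

\section{Fusion systems of blocks}\label{sec:fusion}

We are now in a position to prove the main theorem. We first construct bijections between the points of two equivalent blocks, and then show that they are natural.

\begin{convention}\label{conv:equivalence}
Let $X$ be a stable equivalence of Morita type between $A=R[G]b$ and $B=R[H]c$. Put $I=I_X$ and $J=I_{X^\vee}$. The map $I$ takes values in $V_Q(c)$ and vanishes on the summands of blocks other than $b$; similarly for $J$. We write $V_Q^+(b)$ for the sum of the $V_x$ over the nontrivial points $x\in\cP_b(Q)$.
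\end{convention}

\subsection{Matching points}

\begin{proposition}\label{prop:matching}
There is a bijection $\eta\colon\cP_b(Q)\to\cP_c(Q)$, matching the trivial points, such that $I(V_x)\subseteq V_{\eta x}$ for all $x$. If $x$ is nontrivial, or if $X$ is a Morita equivalence, then $I\colon V_x\to V_{\eta x}$ is an isometric isomorphism with inverse $J$, and it conjugates $Z_x$ onto $Z_{\eta x}$.
\end{proposition}
\begin{proof}
The maps $I$ and $J$ come from maps of spectra, so they commute with inflation. The image of inflation from the trivial group is the summand of the trivial point, which is therefore preserved by both. Its orthogonal complement is $V_Q^+$. As $I$ and $J$ are adjoint by \cref{prop:matrix}(1), they preserve $V_Q^+$ as well.

Let $M$ be the cofibre of the unit $A\to X\otimes_BX^\vee$. By \cref{lem:zeta}, there is an $n$ with $\zeta_M^n=0$. For $y\in V_Q^+(b)$ and any $y'$, \cref{prop:matrix}(2) gives
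\[
|G|^n\mu_M(y,y')=\mu_M(\zeta^ny,y')=0.
\]
So $I_M$ vanishes on $V_Q^+(b)$. By (H1) we have $JI=I_A+I_M$, which is thus the identity on $V_Q^+(b)$. The same argument for the counit shows that $IJ$ is the identity on $V_Q^+(c)$. Since $J$ is adjoint to $I$, the isomorphism $I\colon V_Q^+(b)\to V_Q^+(c)$ is an isometry.

Next we compare centres. Applying $\Hom_{A^e}(A,-)$ to the unit yields a cofibre sequence
\[
Z(A)\longrightarrow\End_{G\times H}(X)\longrightarrow\Hom_{A^e}(A,M),
\]
whose first map is $z\mapsto z_X$. The left action of $\zeta^n$ is compatible with this sequence and is null on the third term. Pass to homotopy fixed points for the trivial action of $Q$. We find that for every $z'\in Z_Q(H)$ there is a $z\in Z_Q(G)$ with $z_X=\zeta_X^nz'_X$. By \cref{prop:matrix}, for $y\in V_Q^+(b)$ and any $y'$,
\[
(Izy,y')=\mu_X(zy,y')=\mu_X(\zeta^ny,z'y')=|G|^n(z'Iy,y').
\]
Hence $I^{-1}z'I=|G|^{-n}z$ on $K\otimes V_Q^+(b)$.

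By \cref{cor:order}, conjugation by $I^{-1}$ therefore embeds $\prod_{x'}K\otimes Z_{x'}$ into $\prod_xK\otimes Z_x$, where the products run over the nontrivial points of $c$ and of $b$. The dimensions of these two algebras are the ranks of $V_Q^+(c)$ and $V_Q^+(b)$, so the embedding is onto. Since $I$ is an isomorphism of lattices, \cref{cor:order} shows that it conjugates $\prod_xZ_x$ onto $\prod_{x'}Z_{x'}$. The factors of these products are local rings. Matching primitive idempotents gives $\eta$.

If $X$ is a Morita equivalence, then both cofibres vanish, and the same argument with $n=0$ applies to all of $V_Q(b)$.
\end{proof}

\subsection{Naturality}

\begin{proposition}\label{prop:natural}
The bijections $\eta$ form a natural isomorphism $\cP_b\cong\cP_c$.
\end{proposition}
\begin{proof}
Every homomorphism of $p$-groups is a surjection followed by a chain of inclusions of index $p$, so it suffices to treat these two cases. Trivial points pull back to trivial points. We may therefore fix a nontrivial point $x=(\varphi,e)\in\cP_b(Q)$.

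Let $\alpha\colon Q'\to Q$ be surjective. Inflation sends $[\varphi,g]$ to $[\varphi\alpha,g]$, so it maps $V_x$ isomorphically onto $V_{\alpha^*x}$. It commutes with $I$, whence $\eta\alpha^*x=\alpha^*\eta x$.

Now let $P\le Q$ have index $p$. For an $R$-module $E$ with trivial action, $Q$ acts on $\Phi(P,E)$ through conjugation automorphisms of $P$. Consider the coinvariants
\[
W(E)=(k\otimes_{\cO}\Phi(P,E))_Q.
\]
Let $P'$ be a proper subgroup of $Q$. By the double coset formula, the restriction to $P$ of a transfer from $P'$ is a sum of transfers from proper subgroups of $P$ if $P'\ne P$. It is a sum of $p$ conjugate elements if $P'=P$. In both cases it vanishes in $W(E)$. So restriction induces a map
\[
\rho\colon\Phi(Q,E)\longrightarrow W(E)
\]
which is natural in $E$.

The module $W(\HH(A))$ is a direct sum of modules $W_\omega$, indexed by the $Q$-orbits $\omega$ in $\cP_b(P)$. By the case of surjections, $\eta$ is $Q$-equivariant on $\cP_b(P)$, and $I(W_\omega)\subseteq W_{\eta\omega}$. We claim that
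\begin{equation}\label{eq:rho}
0\ne\rho(V_x)\subseteq W_{\{x|_P\}}.
\end{equation}
Assume this for both blocks. Then the nonzero module $\rho(V_{\eta x})=I\rho(V_x)$ lies in the summands indexed by $(\eta x)|_P$ and by $\eta(x|_P)$. So these points agree, as desired.

To prove \eqref{eq:rho}, put $C=C_G(\varphi|_P)$ and let $Q$ act on $C$ by conjugation through $\varphi$. Then $C^Q=C_G(\varphi)$, and we write $\Br\colon(kC)^Q\to kC^Q$ for the Brauer homomorphism. We have $\rho[\varphi,g]=[\varphi|_P,g]$, so on the $\varphi$-summand $\rho$ is the map
\[
\HH_0(\cO C^Q)\longrightarrow\HH_0(kC)_Q
\]
induced by inclusion. Via the form $\epsilon$ from the proof of \cref{cor:order}, the dual of the target is $Z(kC)^Q$. For a $Q$-orbit $\omega$ of blocks of $kC$ with sum $e_\omega$, the dual of $W_\omega$ is $Z(kC)^Qe_\omega$. If $z\in Z(kC)^Q$ and $m\in kC^Qe$, then
\[
\epsilon(ze_\omega m)=\epsilon(\Br(z)\Br(e_\omega)m),
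\]
because $m$ is supported on the subgroup $C^Q$.

Write $x|_P=(\varphi|_P,e')$. By the description of normal inclusions of Brauer pairs, $e'$ is $Q$-stable and $\Br(e')e=e$. Hence $\Br(e_\omega)e=0$ for every other orbit $\omega$, which gives the inclusion in \eqref{eq:rho}. For $\omega=\{e'\}$ and $z=1$, the displayed expression is $\epsilon(m)$. This is nonzero for some $m\in kC^Qe$, so $\rho(V_x)\ne0$.
\end{proof}

\begin{theorem}\label{thm:fusion}
Suppose that $R[G]b$ and $R[H]c$ are stably equivalent of Morita type. Then there is an isomorphism $\kappa\colon D\to E$ between defect groups of $b$ and $c$ which identifies $\cF_b$ with $\cF_c$.
\end{theorem}
\begin{proof}
Combine \cref{prop:natural} with \cref{lem:yoneda}.
\end{proof}

\section{Characters and isotypies}\label{sec:isotypies}

It remains to compare the maps $I$ for different $p$-groups at the level of characters. The required relation holds for every representation over the sphere, and we establish it first.

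\subsection{A Lefschetz formula}\label{ssec:lefschetz}

If a representation $Y$ comes from a finite $\Gamma$-complex, then $\chi_Y(Q,g)$ is the Lefschetz number of $g$ on the $Q$-fixed points. The next theorem is then a form of the Lefschetz fixed point theorem. We need it for arbitrary homotopy coherent actions.

\begin{theorem}\label{thm:lefschetz}
Let $Y\in\rep(\Gamma,R)$, let $Q\le\Gamma$ be a $p$-subgroup, and let $g\in C_\Gamma(Q)$ have $p$-part $u$ and $p'$-part $s$. Then
\[
\chi_Y(Q,g)=\chi_Y(Q\langle u\rangle,s).
\]
\end{theorem}

We begin with an elementary instance of the Segal conjecture for compact Lie groups.

\begin{lemma}\label{lem:circle}
Let $\Lambda$ be a compact Lie group with a central circle $\bT$, and let $\xi\in R^0(B\Lambda)$. For every finite $p$-subgroup $L\le\Lambda$ and every $C_{p^n}\le\bT$, the marks of $\xi$ at $L$ and at $L\cdot C_{p^n}$ agree.
\end{lemma}
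\begin{proof}
Let $m_j$ be the mark of the pullback of $\xi$ to $L\times C_{p^j}$, which is also the mark at the image $L\cdot C_{p^j}$. Fix $N>j$. For a finite $(L\times C_{p^N})$-set $S$, the group $C_{p^N}/C_{p^j}$ acts freely on the complement of $S^{L\times C_{p^{j+1}}}$ in $S^{L\times C_{p^j}}$. By \cref{thm:segal}, the pullback of $\xi$ to $L\times C_{p^N}$ is an $\cO$-linear combination of such sets. So $m_j\equiv m_{j+1}$ modulo $p^{N-j}$. This holds for all $N$, hence $m_j=m_{j+1}$.
\end{proof}

We use three facts about topological Hochschild homology.
\begin{enumerate}
\item[(C1)] It is a Morita invariant functor from small stable $\infty$-categories to spectra with an $S^1$-action and a Frobenius map $F\colon\THH\to\THH^{tC_p}$ \cite{BM12,NS18}.
\item[(C2)] We have $\THH(\bS[\Gamma])=\Sigma_+^\infty LB\Gamma$ with the rotation action. Its Frobenius is induced by the map $LB\Gamma\to(LB\Gamma)^{hC_p}$ which precomposes a loop with the $p$-fold cover of the circle \cite[\S IV.3]{NS18}.
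\item[(C3)] For a commutative ring spectrum $R$, the Frobenius is a ring map. The multiplication $m\colon\THH(R)\to R$ is an $S^1$-equivariant ring map, for the trivial action on $R$ \cite[\S IV.2]{NS18}.
\end{enumerate}

\begin{proof}[Proof of \cref{thm:lefschetz}]
The unit $R\to\THH(R)$ is a $p$-adic equivalence, since both sides are connective and its mod $p$ homology is the equivalence $k\to\HH(k/\bF_p)$. By the Segal conjecture for $C_p$, the canonical map $R\to R^{tC_p}$ is an equivalence, and we use it to identify these two $p$-complete spectra. It follows that $m^{tC_p}\circ F\simeq\tau\circ m$ for a ring map $\tau\colon R\to R$. On $\pi_0R=\cO$, and hence on marks, $\tau$ acts by an automorphism of finite order.

The representation $Y$ defines an exact functor $\Perf(\bS[\Gamma])\to\Perf(R)$. Applying $\THH$ and composing with $m$ gives the restriction $t\colon\Sigma_+^\infty LB\Gamma\to R$ of $t_Y$. By (C1) and (C3), the map $t$ is $S^1$-equivariant, and
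\begin{equation}\label{eq:frobenius}
t^{tC_p}\circ F\simeq\tau\circ t.
\end{equation}

Equivariance means that $t$ extends to a class $\xi\in R^0((LB\Gamma)_{hS^1})$. The component of $(LB\Gamma)_{hS^1}$ belonging to $g^p$ is the classifying space of
\[
\Lambda=(C_\Gamma(g^p)\times\mathbb{R})/\langle(g^p,-1)\rangle.
\]
This is the group of automorphisms, covering rotations, of the principal $\Gamma$-bundle on the circle with monodromy $g^p$. The image $\bT$ of $\mathbb{R}$ is a central circle which contains $g^p$. By (H3), the mark of $\xi$ at $Q\langle u\rangle\le C_\Gamma(g^p)$ is $\chi_Y(Q\langle u\rangle,g^p)$.

The bundle with monodromy $g^p$ is the pullback along the $p$-fold cover of the bundle with monodromy $g$. Its group of deck transformations is generated by the element $\gamma=(g,-1/p)\in\Lambda$ of order $p$. Let $\xi'\in\pi_0R^{h(Q\times C_p)}$ be the pullback of $\xi$ along $Q\times\langle\gamma\rangle\to\Lambda$. Restrict \eqref{eq:frobenius} along the map $BQ\to LB\Gamma$ given by $g$. By (C2), the composite
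\begin{equation}\label{eq:tate}
\pi_0(R^{hC_p})^{hQ}\longrightarrow\pi_0(R^{tC_p})^{hQ}\cong\pi_0R^{hQ}\longrightarrow\Phi(Q,R)=\cO
\end{equation}
sends $\xi'$ to $\tau\chi_Y(Q,g)$.

We claim that \eqref{eq:tate} is the mark at $Q\times C_p$. It is $\cO$-linear, so it suffices to check this on a transitive $(Q\times C_p)$-set $S$. If $C_p$ acts trivially, then $S$ maps to its own class in $\pi_0R^{hQ}$, and the claim holds. Otherwise $C_p$ acts freely and the mark is zero. The class of $S$ then factors through $R[S]$, and $R[S]^{tC_p}=0$, so its image is zero as well.

Thus $\tau\chi_Y(Q,g)$ is the mark of $\xi$ at $Q\langle\gamma\rangle$. The element $s$ is a power of $g^p$, so it lies in $\bT$. Therefore $u^{-1}\gamma$ lies in $\bT$, and it has $p$-power order. For large $n$ we get $Q\langle\gamma\rangle\cdot C_{p^n}=Q\langle u\rangle\cdot C_{p^n}$, and \cref{lem:circle} gives
\[
\tau\chi_Y(Q,g)=\chi_Y(Q\langle u\rangle,g^p).
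\]
Iterating, $\tau^a\chi_Y(Q,g)=\chi_Y(Q\langle u\rangle,g^{p^a})$ for all $a\ge1$. Choose $a$ such that $\tau^a$ is the identity on $\cO$ and $g^{p^a}=s$.
\end{proof}

\begin{corollary}\label{cor:permutation}
For $Y\in\rep(Q,R)$, the ordinary character of $Y$ is an $\cO$-linear combination of permutation characters of $Q$.
\end{corollary}
\begin{proof}
The trace of the identity of $Y$ is an $\cO$-linear combination of finite $Q$-sets. Its mark at $\langle u\rangle$ is $\chi_Y(\langle u\rangle,1)$, which equals $\chi_Y(1,u)$ by \cref{thm:lefschetz}.
\end{proof}

\subsection{Isotypies}\label{ssec:isotypy}

In this subsection, $k$ is a splitting field for the subgroups of $G$ and $H$. We recall the definitions from \cite{Bro90} and \cite[Ch.~9]{Lin18}.

For a block $e$ of a group $C$, let $\CF(C,e)=\Hom_{\cO}(\HH_0(\cO Ce),\bar K)$ be its space of class functions. A \emph{perfect isometry} between two such spaces is a linear isomorphism with the following properties. It sends irreducible characters to irreducible characters up to sign. Moreover, it and its inverse preserve both the functions with integral values and the functions which vanish on $p$-singular elements.

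Let $Q\le D$, let $u\in C_D(Q)$, and put $Q'=Q\langle u\rangle$. The \emph{generalized decomposition map}
\[
d^u\colon\CF(C_G(Q),e_Q)\longrightarrow\CF(C_G(Q'),e_{Q'})
\]
sends $\chi$ to the $e_{Q'}$-component of the function which takes the value $\chi(us)$ on $p$-regular elements $s$ and vanishes elsewhere.

Given an isomorphism of fusion systems $\kappa\colon D\to E$, an \emph{isotypy} is a family of perfect isometries
\[
I^Q\colon\CF(C_H(\kappa Q),f_{\kappa Q})\longrightarrow\CF(C_G(Q),e_Q),\qquad Q\le D,
\]
which is compatible with conjugation by the isomorphisms in $\cF_b$ and satisfies $d^uI^Q=I^{Q'}d^{\kappa u}$ for all $Q$ and $u$.

\begin{theorem}\label{thm:isotypy}
A Morita equivalence between $R[G]b$ and $R[H]c$ induces an isotypy between $b$ and $c$. A stable equivalence of Morita type induces perfect isometries $I^Q$ for $1\ne Q\le D$ which satisfy the same compatibilities.
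\end{theorem}
\begin{proof}
We keep \cref{conv:equivalence} and choose $\kappa$ as in \cref{lem:yoneda}. For $Q\le D$, put $x=\iota_b|_Q$. Then $\eta x$ is the class of $(\kappa|_Q,f_{\kappa Q})$, and we define $I^Q$ to be the transpose of $I\colon V_x\to V_{\eta x}$. If $X$ is only a stable equivalence, we assume $Q\ne1$.

By \cref{prop:matching}, $I^Q$ is invertible, and it and its inverse preserve integral functions. The irreducible characters form a basis of eigenvectors for the centre, with pairwise distinct eigencharacters. Since $I$ conjugates $Z_x$ onto $Z_{\eta x}$, there is a bijection $\chi\leftrightarrow\chi'$ of irreducible characters with $I^Q\chi'=\lambda_\chi\chi$ for scalars $\lambda_\chi$. As $I$ is an isometry for the form \eqref{eq:form}, we have $\lambda_\chi^2=1$. Compatibility with an isomorphism $\theta$ in $\cF_b$ holds because $I$ commutes with $\theta^*$.

For the remaining properties, let $Q$ be any $p$-group. Let $C$ be a cyclic $p$-group with a chosen generator, whose order is a multiple of the order of every $p$-element of $G$ and $H$. A homomorphism $Q\times C\to G$ is a pair $(\varphi,u)$, with $u$ a $p$-element of $C_G(\varphi)$. Below, $us$ and $vt$ denote decompositions into $p$-part and $p'$-part. By \eqref{eq:matrix} and \cref{thm:lefschetz},
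\begin{equation}\label{eq:coefficients}
\text{coefficient of }[\psi,vt]\text{ in }I[\varphi,us]
=\text{coefficient of }[(\psi,v),t]\text{ in }I[(\varphi,u),s].
\end{equation}
The maps $I$ and $J$ preserve the image of inflation from $Q$ to $Q\times C$. Being adjoint, they also preserve its orthogonal complement. So the right side of \eqref{eq:coefficients} vanishes if exactly one of $u$ and $v$ is trivial. It follows that $I$ preserves the span of the elements $[\varphi,g]$ with $g$ $p$-regular, and also the span of those with $g$ $p$-singular. The same holds for $J$. Hence the maps $I^Q$ are perfect isometries.

Define $\delta\colon V_{Q\times C}(G)\to V_Q(G)$ by
\[
\delta[(\varphi,u),g]=\begin{cases}[\varphi,ug]&\text{if $g$ is $p$-regular,}\\0&\text{otherwise,}\end{cases}
\]
and likewise for $H$. We have $\delta I=I\delta$. Indeed, on a $p$-singular basis element both sides vanish, by the previous paragraph applied to $Q\times C$. On a $p$-regular basis element, the equality is \eqref{eq:coefficients}.

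Finally, let $Q\le D$ and $u\in C_D(Q)$. Let $\alpha\colon Q\times C\to Q'=Q\langle u\rangle$ be the surjection which sends the generator of $C$ to $u$. On the summands belonging to $\iota_b|_{Q'}$ and $\iota_b|_Q$, the transpose of $\delta\alpha^*$ is $d^u$. On the corresponding summands for $H$, it is $d^{\kappa u}$. Since $I$ commutes with $\delta\alpha^*$ and respects the decomposition by points, we obtain $d^uI^Q=I^{Q'}d^{\kappa u}$.
\end{proof}

\subsection{Further consequences}

We conclude with the application to group rings and with an example. The field $k$ is again arbitrary.

\begin{corollary}\label{cor:groups}
Suppose that one of the following conditions holds:
\begin{enumerate}
\item the principal blocks of $R[G]$ and $R[H]$ are stably equivalent of Morita type;
\item the $\infty$-categories $\Mod(\bS[G])$ and $\Mod(\bS[H])$ are equivalent.
\end{enumerate}
Then $G$ and $H$ have isomorphic Sylow $p$-subgroups and $p$-fusion systems, and $BG_p^\wedge\simeq BH_p^\wedge$.
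\end{corollary}
\begin{proof}
By Brauer's third main theorem, the fusion system of the principal block is that of the group. In case (1), the statement about fusion is therefore \cref{thm:fusion}.

In case (2), base change gives an $R$-linear equivalence $\Mod(R[G])\simeq\Mod(R[H])$, which matches the indecomposable factors. So the principal block of $G$ is Morita equivalent over $R$ to some block $c$ of $H$. The fusion system $\cF_c$ is a subsystem of the fusion system of $H$. By \cref{thm:fusion}, a Sylow $p$-subgroup of $G$ thus embeds into one of $H$, compatibly with fusion. The same holds with $G$ and $H$ interchanged. Counting elements and morphisms shows that the embedding is an isomorphism of fusion systems.

By Oliver's proof of the Martino--Priddy conjecture \cite{Oli04,Oli06}, groups with isomorphic $p$-fusion systems have equivalent $p$-completed classifying spaces.
\end{proof}

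Now let $p=2$ and $\bF_4\subseteq k$. Let $N$ be the extraspecial group of order $27$ and exponent $3$. The quaternion group $Q_8\le\mathrm{SL}_2(\bF_3)$ acts on $N$, fixing the centre, and its central involution $z$ inverts $N/Z(N)$. Put $G=N\rtimes Q_8$, and let $b\in\cO Z(N)$ be the idempotent of a nontrivial character of $Z(N)$. This group is a standard source of the exceptional endotrivial modules for $Q_8$.

\begin{proposition}\label{prop:example}
The algebra $\cO Gb$ is a block, and it is Morita equivalent to $\cO Q_8$. The algebras $R[G]b$ and $R[Q_8]$ are not Morita equivalent.
\end{proposition}
\begin{proof}
We have $\cO Nb\cong M_3(\cO)$, and $Q_8$ acts on this algebra by inner automorphisms. The obstruction to lifting the action to a homomorphism $\omega\colon Q_8\to\mathrm{GL}_3(\cO)$ lies in $H^2(Q_8;\cO^\times)$. It is killed by $8$, and by $3$ using determinants, so it vanishes. Hence $\cO Gb\cong M_3(\cO)\otimes_{\cO}\cO Q_8$, which proves the first claim.

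Under this isomorphism $q\in Q_8$ maps to $\omega(q)\otimes q$. So every irreducible character $\chi$ of $b$ restricts on $Q_8$ to the product of the character of $\omega$ with some $\theta\in\Irr(Q_8)$. The matrix $\omega(z)$ is a non-scalar involution, and it has determinant $1$ because $z$ is a commutator. Its trace is therefore $-1$. Whether $\theta$ has degree $1$ or $2$, we find
\[
\chi(1)-\chi(z)=3\theta(1)+\theta(z)=4.
\]

Suppose $X$ is a Morita equivalence between $R[G]b$ and $R[Q_8]$, and put $Y=X\otimes_{R[Q_8]}R\in\rep(G,R)$. After base change to $\bar K$, the bimodule $X$ gives a derived equivalence of semisimple algebras. So the ordinary character of $Y$ is $\pm\chi$ for an irreducible character $\chi$ of $b$. For a finite $Q_8$-set $S$, the complement of $S^z$ is free, so $|S|-|S^z|$ is divisible by $8$. By \cref{cor:permutation}, we get $\chi(1)-\chi(z)\in8\cO$, a contradiction.
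\end{proof}

\end{document}
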